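\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ds}{ds}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\cn}{cn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Higher genus Riemann minimal surfaces with prescribed flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Riemann's minimal surfaces $R_t$, $t>0$, are periodic and properly embedded in $\R^3$, and they meet each horizontal plane in a circle or a line. We normalize them so that the flux across a compact horizontal section is $(t,0,1)$. They degenerate into catenoids as $t\to0$ and into helicoids as $t\to\infty$.

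W. H. Meeks, J. P\'erez and A. Ros \cite{MPR} proved that, up to similarity, the $R_t$ are the only properly embedded minimal surfaces of genus zero with infinitely many ends. They also proved \cite[Theorem 8.1]{MPR} that, after a similarity, a properly embedded minimal surface of finite genus $k$ with infinitely many ends has horizontal planar ends, two limit ends and flux $(t,0,1)$ for some $t>0$, and that each limit end is asymptotic to a translate of a half of $R_t$. This leaves the question of which pairs $(k,t)$ occur.

The first examples of positive genus are due to L. Hauswirth and F. Pacard \cite{HP}, who glued a Costa--Hoffman--Meeks surface of genus $k\le37$ to two halves of Riemann's surface. F. Morabito \cite{Mo} extended the nondegeneracy result they needed to every $k$. F. Morabito and M. Traizet \cite{MT}, following the periodic construction of \cite{T}, obtained other examples of every genus, finite or infinite, from stacks of planes joined by small necks. These constructions perturb a degenerate object, and they give surfaces only when $t$ is small. We show that there is no restriction on $t$.

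\begin{theorem}\label{th:1}
For every integer $k\ge1$ and every $t>0$, there exists a properly embedded minimal surface of genus $k$ with flux $(t,0,1)$ and two limit ends, each asymptotic to a translate of a half of $R_t$.
\end{theorem}

By the theorem on limit ends quoted above, this is a consequence of the following statement.

\begin{theorem}\label{th:2}
Given $0<t_1\le t_2$, there is an integer $M$ with the following property. Let $I$ be a nonempty set of even integers, any two of which differ by more than $2M$. Then there is a compact connected family of properly embedded minimal surfaces of genus $|I|\le\infty$, with horizontal planar ends $e_n$, $n\in\Z$, two limit ends, and one handle between $e_\nu$ and $e_{\nu+1}$ for each $\nu\in I$, whose fluxes $(t,0,1)$ take all the values $t\in[t_1,t_2]$.
\end{theorem}

The position of the handles is made precise in Section 2. We do not claim that the family is a smooth curve, nor that its members are unique.

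Here is the idea of the proof. Our surfaces are symmetric with respect to a vertical plane, and the height differential identifies one half of such a surface with a flat cylinder cut along slits. The Gauss map is determined by the positions of the slits and of the ends. The distance to the plane of symmetry is a positive harmonic function, and this gives enough estimates to show that the embedded solutions of the period problem with one handle form a compact set when $t$ stays in a compact interval. Among those which have an additional rotational symmetry, only one degeneration is possible as $t\to0$, and it has degree one. It follows that the period problem with one handle has odd degree for every $t$. A nonzero degree is stable under perturbation, so distant handles can be combined without knowing that any surface is nondegenerate.

Several ideas come from earlier work. Combining properness with an analysis of the catenoidal limit is the strategy of \cite{MPR0}. Parity arguments for symmetric minimal surfaces are used in \cite{HW,HTW}, and flat structures are used to describe Weierstrass data in \cite{WW}. Many handles are added by a topological argument in \cite{MaT}. Taking the gaps as unknowns and a conserved quantity as equation is a device of \cite{MT}, and the limit we find as $t\to0$ is the configuration of type $(1,2,1)$ of \cite{T,MT}.

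Section 2 sets up the period problem, and Section 3 linearizes it about Riemann's surfaces. The compactness theorem is proved in Section 4. In Section 5 we study the symmetric surfaces as $t\to0$. The degree is computed in Section 6, where the proof is completed. Two auxiliary results are proved in the appendices.

\section{Weierstrass data on slit cylinders}

We use the coordinate $h=x+iy$ on the cylinder $\C/i\pi\Z$ and call $x$ the height. A \emph{slit} is a closed segment, half line or line parallel to the $x$-axis. Its \emph{front} is the side which faces increasing $y$, and its \emph{back} is the other side.

\begin{definition}
Let $I$ be a set of even integers, and cut $\Z$ into intervals between $\nu$ and $\nu+1$ for each $\nu\in I$. A configuration of type $I$ consists of disjoint slits, one for each interval, and of points $e_n$, $n\in\Z$, each on the slit of its interval, such that:
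\begin{itemize}
\item[(i)] the gaps $d_n=x_{n+1}-x_n$, where $x_n$ is the height of $e_n$, lie between two positive constants;
\item[(ii)] for $\nu\in I$, the slit of $e_\nu$ has a highest point $Q_\nu^-$, the slit of $e_{\nu+1}$ has a lowest point $Q_\nu^+$, and the slits have no other end points;
\item[(iii)] $e_n$ is on the front if $n$ is odd and on the back if $n$ is even, except that $e_\nu$ and $e_{\nu+1}$, $\nu\in I$, may be on either side or at the end point.
\end{itemize}
\end{definition}

We call the $e_n$ \emph{ends} and the $Q_\nu^\pm$ \emph{tips}. We write
\[
Q^+_\nu-Q_\nu^-=2a_\nu+i\gamma_\nu,\qquad
x_{\nu+1}=x(Q_\nu^+)+\tfrac12\log(1+(s_\nu^+)^2),\qquad
x_\nu=x(Q_\nu^-)-\tfrac12\log(1+(s_\nu^-)^2),
\]
where $\gamma_\nu\in\R/\pi\Z$, and where $s^+_\nu>0$ if $e_{\nu+1}$ is on the front and $s_\nu^->0$ if $e_\nu$ is on the back. Up to translation, a configuration is described by the $(a_\nu,\gamma_\nu,s_\nu^+,s_\nu^-)$, $\nu\in I$, and the $d_n$, $n\notin I$. The slits being disjoint, $a_\nu>0$ or $\gamma_\nu\ne0$. If $a_\nu<0$ two slits \emph{overlap}, and their complement consists of two strips between the heights of the tips. When $|I|>1$ we only consider configurations in which the $(a_\nu,\gamma_\nu)$ stay in a compact set and the pairs of tips are far from each other.

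Let $A$ be the bordered Riemann surface obtained by cutting the cylinder along the slits. A local coordinate at a tip $Q$ is $\sqrt{h-Q}$, so $dh$ has a simple zero there. Let $\kappa_n$ be a simple curve in $A$ which goes once around the cylinder, in the direction of increasing $y$, and separates the $e_j$, $j\le n$, from the $e_j$, $j>n$. If $n\in I$ it is closed. Otherwise it joins the front and the back of the slit of $e_n$ at height $(x_n+x_{n+1})/2$. The next lemma is proved in Appendix A.

\begin{lemma}\label{le:g}
There is a meromorphic function $g$ on $A$, unique up to a constant factor, such that:
\begin{itemize}
\item[(i)] its divisor is $\sum_n 2(-1)^ne_n+\sum_\nu(Q_\nu^--Q_\nu^+)$;
\item[(ii)] $g\,dh$ has constant argument along each component of the oriented boundary $\partial A$;
\item[(iii)] $\arg g$ increases along $\kappa_n$ by $2\pi$ if $n\in I$, and by $(-1)^n\pi$ otherwise;
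\item[(iv)] $g'/g$ is bounded at any fixed distance from the ends and the tips.
\end{itemize}
The bound in (iv) is uniform as long as the gaps are bounded below and the $(a_\nu,\gamma_\nu)$ stay in the union of a compact set and $\{a\ge1\}$. Under these conditions $g'/g$ depends continuously on the configuration, for convergence on bounded sets. This includes the limits in which some ends or tips escape to infinity.
\end{lemma}

Expanding in Fourier series, we see that at a distance $D\ge1$ from the heights of all the ends and tips, and outside the overlaps,
\begin{equation}\label{eq:neck}
g'/g=\sigma+O(e^{-D}),
\end{equation}
where $\sigma=\pm1$ in a strip and $\sigma=2$ in a cylinder.

Let $\chi_\nu\in\R/2\pi\Z$ be the argument of $g\,dh$ on the slit of $e_{\nu+1}$ minus its argument on the slit of $e_\nu$. We assume $|\chi_\nu|<\pi$. We set
\[
\alpha_n=\int_{\kappa_n}g\,dh,\qquad \beta_n=\int_{\kappa_n}\frac{dh}{g},\qquad F_n=-\Im\alpha_n\,\Im\beta_n .
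\]
Here the phase of $g$ is chosen so that $g\,dh\ge0$ on the slit of $e_n$ if $n\notin I$, and so that the two arguments just mentioned are $\pm\chi_\nu/2$ if $n=\nu\in I$. The remaining positive factor does not affect $F_n$. For $\nu\in I$ we assume that $\Im\alpha_\nu>0>\Im\beta_\nu$, and we fix this factor by $\Im\alpha_\nu=-\Im\beta_\nu$. Then $\Im\int(g+1/g)\,dh$ is single valued between $\kappa_{\nu-2}$ and $\kappa_{\nu+2}$. Let $Y_\nu$ be its increment from the front end point of $\kappa_{\nu-2}$ to the back end point of $\kappa_{\nu+2}$. The period problem with parameter $t>0$ is the system
\begin{equation}\label{eq:per}
\Phi_n:=\frac{F_n}{(\pi t)^2}-1=0\quad(n\in\Z),\qquad
\Theta_\nu:=\Big(\chi_\nu,\ \frac{\Re(\alpha_\nu-\beta_\nu)}{t},\ Y_\nu\Big)=0\quad(\nu\in I).
\end{equation}
When $I$ is empty we also require $\Im\alpha_0>0$.

\begin{lemma}\label{le:X}
For a solution of \eqref{eq:per}, the formula
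\[
X=(X_1,X_2,X_3)=\Big(\tfrac12\Re\int(g-1/g)\,dh,\ \tfrac12\Im\int(g+1/g)\,dh,\ x\Big)
\]
defines a proper minimal immersion of the double of $A$ minus the $e_n$, with $X_2=0$ on $\partial A$. It has genus $|I|$, a horizontal planar end at each $e_n$, two limit ends, and flux $2\pi(t,0,1)$.
\end{lemma}

\begin{proof}
Since the $\chi_\nu$ vanish, we can take $g\,dh\ge0$ on all of $\partial A$. The differences $\Im(\alpha_n-\alpha_{n-1})$ and $\Im(\beta_n-\beta_{n-1})$ are $\pi$ times the residues at $e_n$ of $g\,dh$ and $dh/g$. One of these two forms is regular at $e_n$, and $F_n$ is a nonzero constant. Hence all residues vanish, and with a single normalization of $g$ we have
\begin{equation}\label{eq:flux}
\Im\alpha_n=-\Im\beta_n=\pi t\qquad(n\in\Z).
\end{equation}
The functions $X_1$ and $X_2$ are now single valued, and $X_2$ is constant on each slit. These constants agree because $Y_\nu=0$, so $X$ extends by reflection. The metric $\frac12(|g|+|g|^{-1})|dh|$ is regular at the tips which are not ends. At $e_n$, one of $g\,dh$ and $dh/g$ has a double pole without residue while $dh$ is regular, so $e_n$ is an embedded planar end. The flux is given by \eqref{eq:flux}.
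\end{proof}

We say that a solution is \emph{embedded} if $X$ is injective.

\begin{lemma}\label{le:open}
Suppose that a sequence of solutions converges on bounded sets, as in Lemma \ref{le:g}, to an embedded solution with $t>0$. Then for each $R$ the parts of the surfaces where $|x|\le R$ are eventually embedded.
\end{lemma}

\begin{proof}
Away from the ends the immersions converge smoothly. Near an end, $1/(X_1+iX_2)$ converges in $C^1$ to a local diffeomorphism, so the surfaces are graphs there. Different ends have different limit heights.
\end{proof}

\section{Riemann's surfaces and the linearized period problem}

Let $I$ be empty and let the slit be $y=0$. For $x_n<x<x_{n+1}$ we have
\begin{equation}\label{eq:prod}
g=\lambda\,e^{(-1)^nh}\prod_{j\le n}\big(1+(-1)^je^{x_j-h}\big)^{2(-1)^j}\prod_{j>n}\big(1+(-1)^je^{h-x_j}\big)^{2(-1)^j}.
\end{equation}
When all the gaps are equal to $T$, these are the Weierstrass data of $2\pi R_t$, and $t\mapsto T=T(t)$ is a decreasing homeomorphism of $(0,\infty)$; see \cite[Section 2]{MPR}. From now on we use $\delta_n=d_n-T(t)$ as a parameter in place of $d_n$. In this section the constants are uniform for $t\in(0,t_2]$.

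\begin{lemma}\label{le:L}
When $I$ is empty and $\|\delta\|_\infty$ is small, $\Phi=L\delta+O(\|\delta\|_\infty^2)$ in $\ell^\infty(\Z)$, where the symmetric matrix $L=L(t)$ satisfies
\begin{equation}\label{eq:L}
L\le-c\ \text{ on }\ell^2,\qquad |L_{nj}|\le Ce^{-c|n-j|}.
\end{equation}
Any symmetric matrix which is indexed by a subset of $\Z$ and satisfies \eqref{eq:L} has an inverse on $\ell^\infty$, whose norm is bounded in terms of $c$ and $C$.
\end{lemma}

\begin{proof}
The numbers $\Im\alpha_n$ and $\Im\beta_n$ are $\pi$ times the constant terms of the Laurent series in $e^h$ of \eqref{eq:prod} and of its reciprocal. We compute $\alpha_n$ at a fixed small distance from the even one of $e_n,e_{n+1}$, and $\beta_n$ near the odd one. This gives
\begin{equation}\label{eq:Fn}
F_n=4\pi^2e^{-d_n}G_n(d),
\end{equation}
where $G_n$ is holomorphic and bounded when the $\Re d_j$ are bounded below by a positive constant, depends exponentially little on distant gaps, and tends to $1$ as $\inf\Re d_j\to\infty$. In particular $4e^{-T}/t^2\to1$ as $t\to0$. Cauchy's estimates give the expansion of $\Phi$, and $L\to-\mathrm{Id}$ as $t\to0$.

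To identify $L$, put $k_m(d)=2/(e^d-(-1)^m)$ and $\Pi_n=\sum_{i\le n<j}k_{j-i}(x_j-x_i)$. For odd $n$, logarithmic differentiation of \eqref{eq:prod} gives
\[
g=\frac{c_n}{(h-e_n)^2}\Big(1+(\Pi_n-\Pi_{n-1})(h-e_n)+\cdots\Big),\qquad c_n>0.
\]
So to first order at $\delta=0$ we have $\Phi_n-\Phi_{n-1}=(c_*/t)(\Pi_n-\Pi_{n-1})$, where $c_*$ is the common value of the $c_n$. The same holds for even $n$, by the symmetry which exchanges zeros and poles. For finitely supported $\delta$, both $L\delta$ and $D\Pi\,\delta$ tend to $0$ at infinity. Hence $L=(c_*/t)D\Pi$, that is,
\[
\langle L\delta,\delta\rangle=-\frac{c_*}{t}\sum_{i<j}\big|k'_{j-i}((j-i)T)\big|\,(\delta_i+\dots+\delta_{j-1})^2,
\]
and $L$ is symmetric. Since $c_*/t\sim e^T/2$ as $t\to0$, we obtain \eqref{eq:L}.

Finally, conjugation by the weight $e^{\mu|n-n_0|}$, with $\mu$ small, changes a matrix satisfying \eqref{eq:L} by an operator of norm less than $c/2$ on $\ell^2$. The entries of the inverse therefore decay exponentially away from the diagonal.
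\end{proof}

\begin{lemma}\label{le:tail}
Consider configurations of any type for which the bound of Lemma \ref{le:g} is uniform. Suppose that the part of $A$ between $\kappa_{n-m}$ and $\kappa_{n+m}$ is a strip, and that $|\delta_j|\le\e$ for $|j-n|\le m$, with $\e$ small. Then
\[
\Phi_n=\sum_{|j-n|\le m}L_{nj}\delta_j+O(\e^2+e^{-cm}).
\]
\end{lemma}

\begin{proof}
Let $g_0$ be the function \eqref{eq:prod} with the same ends in this strip and all other gaps equal to $T$. In the strip, $\log|g/g_0|$ is harmonic with Neumann boundary condition and zero flux, and its gradient is bounded near the two extremities. So $g/g_0$ is a constant times $1+O(e^{-cm})$ between the heights $x_n$ and $x_{n+1}$. On the segments used to derive \eqref{eq:Fn}, $|g_0|$ and $1/|g_0|$ are bounded by a constant times the corresponding values of $|\Im\alpha_n|$ and $|\Im\beta_n|$. Hence $F_n$ changes by a factor $1+O(e^{-cm})$, and Lemma \ref{le:L} applies.
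\end{proof}

\section{Compactness of the family of embedded surfaces of genus one}

In this section and the next one $I=\{0\}$, and we drop the index $\nu$. The slits are $S^-=(-\infty,-a]$ and $S^+=[a,\infty)+i\gamma$. The involution $\rho(h)=i\gamma-h$ acts on configurations by exchanging $s^+$ with $s^-$ and $d_n$ with $d_{-n}$, and it replaces $g$ by $-1/g\circ\rho$. It exchanges $\Phi_n$ with $\Phi_{-n}$, preserves $\chi$ and $\Re(\alpha_0-\beta_0)$, and changes the sign of $Y$. Statements about $S^+$ therefore have counterparts for $S^-$.

We shall consider sequences of solutions with $t$ bounded. We omit the index of the sequence and pass to subsequences freely. After a translation, and sometimes a dilation, the domains $A$ converge, and $A_\infty$ denotes a component of the limit. A point of $\partial A_\infty$ is \emph{regular} if $\partial A$ converges smoothly near it in local conformal coordinates; it may be a tip. We write $\partial_{\bf n}$ for the inner normal derivative in such coordinates.

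By \eqref{eq:flux}, the harmonic functions
\[
U^+=\Im\int g\,dh-ty,\qquad U^-=\Im\int\frac{dh}{g}+ty
\]
are single valued on $A$ and constant on each slit. We normalize them by $U^\pm=0$ on $S^\pm$. Since $X_2=0$ on both slits, they take the same value $b$ on the other slit. If $\omega$ is the harmonic measure of $S^-$, we can write
\[
U^+=b\,\omega+p,\qquad U^-=b\,(1-\omega)+q,\qquad X_2=\tfrac12(p+q),
\]
where $p$ vanishes on $\partial A$ except at the odd ends, and $q$ except at the even ends.

\begin{lemma}\label{le:pos}
For any solution, $b>0$ and $p,q,X_2>0$ in the interior of $A$. Moreover, along a sequence of solutions, the following estimates hold locally uniformly in $A_\infty$.
\begin{itemize}
\item[(a)] If an even end of $S^+$ converges to a regular point of $\partial A_\infty$, then $U^+=O(t)$.
\item[(b)] If in addition an odd end of $S^+$ converges to such a point, then $X_2$, $g$ and $1/g$ are $O(t)$.
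\end{itemize}
\end{lemma}

\begin{proof}
Since $g\,dh\ge0$ on $\partial A$, the singular part of $p$ or $q$ at an end is a positive multiple of the Poisson kernel. Far from the tips, the mean of $\log|g|$ over a level has slope $(-1)^n$ between $x_n$ and $x_{n+1}$. As the gaps lie between positive constants, Lemma \ref{le:g} gives $\big|\log|g|\big|\le\theta|x|+C$ on the $\kappa_n$, for some $\theta<1$. The strips have width $\pi$, so the Phragm\'en--Lindel\"of principle gives $p,q>0$. At $Q^+$ both $dh$ and $dh/g$ vanish, so $b\,\partial_{\bf n}\omega=\partial_{\bf n}q>0$, and $b>0$.

At an even end of $S^+$ the form $g\,dh$ vanishes, so $\partial_{\bf n}U^+=O(t)$. Since $U^+$ is positive and vanishes on $S^+$, the Hopf and Harnack inequalities give (a). Hence $p$ and $b\,\omega$ are $O(t)$. At an odd end of $S^+$ the form $dh/g$ vanishes, so $\partial_{\bf n}q=b\,\partial_{\bf n}\omega+O(t)=O(t)$, and $q=O(t)$. Finally $g=t+2i\,\partial_hU^+$ and $1/g=-t+2i\,\partial_hU^-$.
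\end{proof}

A \emph{free rectangle} is a rectangle in $A$ whose two edges parallel to the $x$-axis lie on $\partial A$ and contain no end or tip. If it has width $w$ and length $\Lambda w/\pi$, we call $\Lambda$ its \emph{aspect}.

\begin{lemma}\label{le:free}
On the middle cross segment of a free rectangle, $wg'/(\pi g)$ tends to $1$ or $-1$ as $\Lambda\to\infty$, uniformly over all solutions. Consequently, for large $\Lambda$, $\log|g|$ changes by at least $\Lambda/2$ along the rectangle, and the imaginary part of the integral of $g\,dh$ across it is $O(we^{-\Lambda/4})$.
\end{lemma}

\begin{proof}
Dilate and translate so that the rectangles converge to $0<y<\pi$, and let $\mu$ be the value of $X_2$ at the centre. By positivity, $X_2/\mu\to(c_+e^x+c_-e^{-x})\sin y$ with $(c_+,c_-)\neq0$. After reflection this gives
\[
(g+1/g)/2\mu\to c_+e^h+c_-e^{-h}
\]
on $\C/2\pi i\Z$. As $|g+1/g|\ge2$ on the edges, $\mu$ is bounded below. So $g/\mu$ and $1/(g\mu)$ converge, and each limit is $O(e^{|x|})$ and either vanishes identically or has no zero. Each is thus a multiple of $1$, $e^h$ or $e^{-h}$, and they are not both constant. Hence $g'/g\to\pm1$.

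Because $X_2$ vanishes on both edges, the integrals of $g\,dh$ and $dh/g$ across the rectangle have opposite imaginary parts, which do not depend on the cross segment. We estimate the first where $|g|$ is small and the second where $|g|$ is large, and multiply.
\end{proof}

From now on the solutions are embedded. Then
\begin{equation}\label{eq:eight}
\text{the overlap contains at most eight ends.}
\end{equation}
Indeed, a cross segment of either strip doubles to a simple closed plane curve, so $\arg g$ varies along it by $\pm\pi$. This variation increases by $2\pi$ when we pass an even end and decreases by $2\pi$ when we pass an odd one. The ends of each strip therefore alternate in parity. Now $e_{-4}$ and $e_{-2}$ are on the back of $S^-$, while $e_{-3}$ is on its front, which bounds the other strip. So $e_{-4}$ is below the overlap, and likewise $e_5$ is above it.

\begin{lemma}\label{le:lim}
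Suppose that $A_\infty$ is a strip, or a cylinder with two disjoint slits, and that $X_2$ is locally bounded in $A_\infty$. Then $g$ converges to a function which is meromorphic up to $\partial A_\infty$. Near regular points the convergence holds up to the boundary, and no two ends have the same limit. The limit of $X$ is a proper embedding, whose ends have distinct heights.
\end{lemma}

\begin{proof}
The functions $p$, $q$ and $g+1/g$ are locally bounded, hence so are $g$, $1/g$ and $b\nabla\omega$. Near a point of the front which is not a tip, $q$ has at most one pole, namely $e_0$. By positivity and reflection, $1/g$ converges up to the boundary there, except at the limit of that pole. The same holds for $g$ on the back. So the ends are locally finite in number near such points.

Nonregular points occur only when the two slits meet in the limit, and then there is one on each edge of $A_\infty$. Near the one on the front, the limit of $U^-$ is nonnegative and has constant boundary values on each side of the point. So the limit of $1/g$ has at most a double pole there. The other point is treated in the same way.

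Suppose that two ends converge to the same regular point, say of $S^+$. Take a small half disc around it, with coordinate $w$, such that $g$ converges on the semicircle to a function without zeros or poles. Let $e$ be the end of least index in the half disc; we may assume that it converges to the centre. Let $\Omega$ be the one of $g\,dh$ and $dh/g$ which has a pole at $e$. If $e=e_1$, the other poles of $\Omega$ in the half disc lie on one side of $e$ and its zeros on the other. If not, the centre is not a tip, and the other ends in the half disc are poles of $\Omega$ lying on one side of $e$.

In both cases, for a suitable sign, the harmonic function $\pm\arg\big((w-e)^2\Omega/dw\big)$ vanishes on the diameter near $e$, does not decrease as we move away from $e$ along the diameter, and is at least $2\pi$ beyond a point which tends to $e$. Its oscillation on the semicircle is bounded, so it is bounded below there. Its normal derivative at $e$ therefore tends to $+\infty$. But this derivative vanishes, because $\Omega$ has no residue. So ends do not collide, and the convergence up to the boundary follows from the maximum principle.

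The limit of $X$ is a proper minimal immersion of a connected surface, and it has no transverse self-intersection. It is thus a covering of an embedded surface. It has a connected level curve with turning number $\pm1$, so the covering is trivial. Its ends of bounded height are then planar. They have distinct heights, since disjoint ends of finite total curvature are a positive distance apart \cite{LaR}.
\end{proof}

The next result shows that the handle cannot pinch off.

\begin{proposition}\label{pr:pinch}
There is no sequence of embedded solutions such that $t$ is bounded, $\gamma\to0$, $a\to a_\infty\in(-\infty,0]$, and $X_2$ is locally bounded in the limit strip.
\end{proposition}

\begin{proof}
\emph{Case 1: $a_\infty=0$.} The tips converge to one point of the cylinder, which gives two points $P,P'\in\partial A_\infty$ of height $0$. By Lemma \ref{le:lim}, the limit $X_\infty$ is an embedding and one of these points, say $P$, is not an end. The tangent plane at $P$ is not horizontal, as $dh\ne0$. Fix a ball $B$ centred at $X_\infty(P)$, so small that the limit surface meets it in an almost flat disc and that a neighbourhood of $P'$ is mapped outside $B$.

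Let $\Sigma$ be the image of the part of the double of $A$ lying within flat distance $\eta$ of the limit tip. It is connected and lies in the slab $|X_3|\le\eta$. If $\eta$ is small then, far enough in the sequence, one of its two boundary curves is inside $\frac1{10}B$ and the other is outside $B$. Some component $\Sigma'$ of $\Sigma\cap(B\setminus\frac1{10}B)$ therefore meets the sphere $\partial(\frac12B)$. By embeddedness, $\Sigma'$ lies on one side of the almost flat annulus of the same surface which converges to our disc.

Take a compact piece of a vertical catenoid, very small compared with $B$ but chosen before $\eta$, whose boundary circles lie above and below the slab. Move its centre along the equator of $\partial(\frac12B)$, starting on the other side of the annulus. It is initially disjoint from $\Sigma'$ and it eventually meets $\Sigma'$. The first contact is interior to both surfaces, which contradicts the maximum principle.

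\medskip
\emph{Case 2: $a_\infty<0$.} One strip of the overlap has width $r\to0$ and aspect $\Lambda=2\pi|a|/r$, so $\log(1/r)=o(\Lambda)$. Fix a small $\eta>0$. By \eqref{eq:eight}, we can choose cross segments $\sigma_1,\sigma_2$ of this strip, within distance $\eta|a|$ of its two extremities, in the middle of free rectangles whose aspect tends to infinity. The midpoint of $\sigma_j$ is joined to a fixed point of $A_\infty$ by a path along which $\int|dh|/\operatorname{dist}(\cdot,\partial A)\le C\eta\Lambda$. We apply Harnack's inequality to $X_2$ along these paths, and use $|g|+1/|g|\le2|\nabla X_2|+2$ and Lemma \ref{le:free}. We find that the images of the paths have length at most $K$, and that $|g|+1/|g|\le K$ within distance $r$ of $\sigma_j$, where
\[
K=e^{C\eta\Lambda}
\]
and $C$ does not depend on $\eta$.

Let $\mathcal R$ be the rectangle between $\sigma_1$ and $\sigma_2$. Let $v=\Im\int g\,dh$ and $\tilde v=\Im\int dh/g$ vanish on its front edge. Their values on the back edge are opposite, say $m$ and $-m$. Along $\sigma_j$, $\arg g$ moves monotonically from $0$ to $\pm\pi$. So $\partial_yv=\Re g$ and $\partial_y\tilde v=\Re(1/g)$ change sign once, from positive to negative. It follows that
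\[
v\ge\min(0,m),\qquad \tilde v\ge\min(0,-m)
\]
on the $\sigma_j$, and hence in $\mathcal R$, since the poles are positive. If $m\ge0$, Hopf's lemma shows that $g$ has no zero on the front edge and no pole on the back edge. If $m\le0$, the same holds with the edges exchanged. In either case the poles of $v$ lie on one edge and those of $\tilde v$ on the other.

Write
\[
v=\sum c_jP_j+O(K),\qquad \tilde v=\sum\tilde c_j\tilde P_j+O(K),\qquad c_j,\tilde c_j>0,
\]
where $P_j,\tilde P_j$ are Poisson kernels of $\mathcal R$, normalized after a dilation to width $\pi$. Consider the middle line of $\mathcal R$, shortened by $r$ at each extremity. The increment of $X_1$ along it is $\frac12\int\partial_y(v-\tilde v)\,dx$. In an infinite strip, the integral of a Poisson kernel over a line $y=\text{const}$ is a linear function of $y$ which vanishes on the edge opposite to the pole. So $\int\partial_yP_j\,dx$ and $-\int\partial_y\tilde P_j\,dx$ all converge to the same nonzero constant. The bounded parts contribute $O(K\Lambda)$. On the other hand $X_1$ is single valued, so the paths chosen above show that the increment is $O(K)$. Hence $\sum c_j+\sum\tilde c_j=O(K\Lambda)$, and
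\[
|g|+1/|g|=O(K\Lambda/r)
\]
on the middle line. But by \eqref{eq:eight}, $\mathcal R$ contains a free rectangle of aspect $\Lambda/10$, along which $\log|g|$ changes by at least $\Lambda/20$. This is a contradiction when $\eta$ is small.
\end{proof}

\begin{proposition}\label{pr:comp}
For $0<t_1\le t_2$, the embedded solutions of type $\{0\}$ with $t\in[t_1,t_2]$ form a compact set for the supremum norm on the parameters. On this set $\delta_n\to0$ uniformly as $|n|\to\infty$.
\end{proposition}

\begin{proof}
The imaginary parts of the integrals of $g\,dh$ over the one or two segments of a level add up to $\pi t\ge\pi t_1$. By Lemma \ref{le:free}, there is a $D$ such that every interval of heights of length $D$ contains an end or a tip, unless $a>0$ and the interval meets $(-a,a)$. Together with \eqref{eq:eight}, this bounds $a$ from below.

It also shows that there are ends of both parities within a bounded distance of any height above $|a|+1$, so Lemma \ref{le:pos}(b) applies there. If $a\to+\infty$, then $g$ and $1/g$ are bounded on the circle $x=a-1$, and likewise on the circle $x=1-a$. This is impossible, because the mean of $\log|g|$ has slope $2$ between these circles. So $a$, $s^\pm$ and all the gaps are bounded, and $X_2$ is locally bounded.

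By Proposition \ref{pr:pinch}, the slits remain disjoint in the limit. By Lemma \ref{le:lim}, each gap has a positive limit and the limit surface is embedded.

Finally, translate the configurations by $-x_n$, where $|n|\to\infty$ along the sequence. By Lemmas \ref{le:pos} and \ref{le:lim}, the limit is a properly embedded minimal surface of genus zero with infinitely many ends and flux $2\pi(t,0,1)$. By the classification in \cite{MPR} it is $2\pi R_t$, so $\delta_n\to0$. The parameters therefore converge uniformly to those of a configuration, which is a solution by Lemma \ref{le:g}.
\end{proof}

\section{The symmetric surfaces as the flux becomes vertical}

A configuration is \emph{symmetric} if it is fixed by $\rho$. We then write $s=s^\pm$, and we have $g\circ\rho=-1/g$, $\beta_0=-\alpha_0$ and $Y=0$. For a symmetric solution, $\Re\alpha_0=0$ and $U^-=U^+\circ\rho$, and we can assume that $X\circ\rho=(-X_1,X_2,-X_3)$.

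\begin{lemma}\label{le:a}
For embedded symmetric solutions, $a\to+\infty$ and $\inf_{n\ge1}d_n\to\infty$ as $t\to0$.
\end{lemma}

\begin{proof}
We first observe that $X_2$ is locally bounded in any $\rho$-invariant limit domain $A_\infty$ which has a regular boundary arc that the ends avoid. If not, a multiple of $X_2$ converges to a positive harmonic function which vanishes on this arc, and is therefore not constant. Then $|g+1/g|\to\infty$ outside a discrete set. By connectedness, either $g\to\infty$ or $g\to0$ outside this set. This contradicts $g\circ\rho=-1/g$.

\emph{Suppose that $a\to-\infty$.} Both strips of the overlap are invariant under $\rho$. Dilate each of them to width $\pi$. By \eqref{eq:eight}, the observation above and Lemma \ref{le:lim}, each converges to a properly embedded minimal surface of genus zero. The limit of $X_2$ is positive and has finitely many poles, so the limit of $g$ is a rational function of $e^h$ and the total curvature is finite. By the theorem of L\'opez and Ros \cite{LR}, a nonflat complete embedded minimal surface of genus zero and finite total curvature is a catenoid. Here its axis is vertical, its waist has radius $1$ and, by symmetry, its centre is the origin. In particular no end remains at a bounded distance in these limits.

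Let $w\le w'$ be the two widths, with $w/w'\to\lambda$. We have two disjoint pieces of surface, which are close to concentric catenoids of waist radii $w/\pi$ and $w'/\pi$. If $\lambda=1$, the normalized distance between them converges to a positive Jacobi field on the catenoid, which is impossible because the catenoid is unstable. If $0<\lambda<1$, the two limit catenoids cross transversally. If $\lambda=0$, the first piece stays inside the second one for $|x|\le1$, so it has no end there. By Lemma \ref{le:free}, its level curve at height $1/2$ is almost a circle, of radius at least $cwe^{c/w}$. This is too large to fit inside the second piece.

\emph{Suppose that $a$ is bounded.} No even end of $S^+$ converges to a regular point of $\partial A_\infty$. Otherwise Lemma \ref{le:pos}(a) would give $U^+\to0$, so $U^-\to0$, and both $g$ and $1/g$ would tend to $0$. In particular the ends avoid an arc of the back of $S^+$, and $X_2$ is locally bounded. By Proposition \ref{pr:pinch} the slits remain disjoint, so all boundary points are regular and $x_2\to\infty$.

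Conformally, $A_\infty$ is an annulus with two boundary points $P^\pm$, where $x=\pm\infty$, removed. The limits of $U^\pm$ are nonnegative, and constant on each boundary circle except at $P^\pm$ and at the limits of $e_0$ and $e_1$. So the limits of $g\,dh$ and $dh/g$ have at most double poles at these points, without residues. Their product $dh^2$ has double poles at $P^\pm$. Hence at each of $P^\pm$ one of the two forms has a double pole and the other has neither a zero nor a pole. Lemma \ref{le:g}(iii) tells us which. The limit $\Omega$ of $g\,dh$ has divisor
\begin{equation}\label{eq:div}
2Q^--2P^+\qquad\text{or}\qquad 2Q^-+2e_0-2e_1-2P^-,
\end{equation}
according to whether $x_1\to\infty$ or not. We show in Appendix B that $\Re\int_{\kappa_0}\Omega\ne0$ in both cases. This contradicts $\Re\alpha_0=0$.

Hence $a\to+\infty$. If $d_n$ stayed bounded for some $n\ge1$, possibly varying along the sequence, Lemma \ref{le:pos}(b) would give $g\to0$ and $1/g\to0$ near the height $x_n$.
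\end{proof}

\begin{lemma}\label{le:asy}
For symmetric configurations, as $a\to+\infty$ and $\inf_{n\ge1}d_n\to\infty$,
\[
\chi=2\gamma+4\arg(i-s)+o(1),\qquad
\beta_0=\frac\pi2\,e^{-2a-i\chi/2}\Big(\frac{s^2-3-4is}{1+s^2}+o(1)\Big).
\]
Moreover $F_n=4\pi^2e^{-d_n}(1+o(1))$ uniformly in $n\ge2$ and, if $s$ is bounded,
\[
F_1=4\pi^2e^{-d_1}\Big(\frac{s}{\sqrt{1+s^2}}+o(1)\Big).
\]
\end{lemma}

\begin{proof}
Seen from $Q^+$, the domain converges to a cylinder with one slit. We parameterize it by the upper half plane minus the point $i$, setting $h=a+i\gamma+\frac12\log(1+z^2)$. Then $e_1$ is the point $z=s$. Let $g_+=e^{-i\chi/2}g$. By Lemma \ref{le:g}, there is a $\lambda>0$ such that
\begin{equation}\label{eq:gz}
g_+=\lambda\,\frac{1+z^2}{z\,(z-s)^2}\,(1+o(1))
\end{equation}
on compact sets, and this remains valid when $s\to\pm\infty$. By \eqref{eq:neck}, near $x=0$ we have
\[
g_+=\frac{\lambda\,e^{2(h-a-i\gamma)}}{i\,(i-s)^2}\,(1+o(1)).
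\]
The relation $g\cdot(g\circ\rho)=-1$ now gives $\lambda=e^{2a}(1+s^2)(1+o(1))$ and the formula for $\chi$. The formula for $\beta_0$ follows from
\[
2\pi i\operatorname*{Res}_{z=i}\frac{z^2(z-s)^2}{(1+z^2)^2}=\frac\pi2\,(s^2-3-4is).
\]

Let $s$ be bounded. Since $dh/g_+$ is regular at $e_1$, we also get $\Im\beta_1=-2\pi(s+o(1))/\lambda$. Near $e_2$, Lemma \ref{le:g}, \eqref{eq:neck} and \eqref{eq:gz} give
\[
g_+=\lambda e^{a+i\gamma-h}\,(1+e^{h-i\gamma-x_2})^2\,(1+o(1)).
\]
So $\Im\alpha_1=2\pi\lambda e^{a-x_2}(1+o(1))$, where $x_2-a=d_1+\frac12\log(1+s^2)$. This gives $F_1$. For $n\ge2$ the same computation, made at $e_n$ and at $e_{n+1}$, gives $F_n$.
\end{proof}

We replace the parameter $a$ by $\bar a=a+\frac12\log t$. Recall that $4e^{-T}/t^2\to1$. By Lemma \ref{le:asy}, the period problem for symmetric configurations extends continuously to $t=0$. There it consists of $\chi=2\gamma+4\arg(i-s)=0$ and
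\[
\frac\pi2\,e^{-2\bar a-i\chi/2}\,\frac{s^2-3-4is}{1+s^2}=-i\pi,\qquad
\frac{s\,e^{-\delta_1}}{\sqrt{1+s^2}}=1,\qquad e^{-\delta_n}=1\quad(n\ge2).
\]
This system has exactly one solution $\xi_0$, given by
\[
s=\sqrt3,\qquad\gamma=\pi/3,\qquad e^{2\bar a}=e^{\delta_1}=\sqrt3/2,\qquad\delta_n=0\quad(n\ge2).
\]
It is nondegenerate, since the argument of $s^2-3-4is$ has nonzero derivative at $s=\sqrt3$.

\begin{proposition}\label{pr:zero}
As $t\to0$, the embedded symmetric solutions converge to $\xi_0$ in the supremum norm. Conversely, every symmetric solution with $t>0$ small which is close enough to $\xi_0$ is embedded.
\end{proposition}

\begin{proof}
By Lemma \ref{le:a}, Lemma \ref{le:asy} applies. The equations $\chi=0$, $\Re\beta_0=0$ and $\Im\beta_0=-\pi t$ give $s\to\sqrt3$, and the convergence of the other parameters follows.

Now consider symmetric solutions which converge to $\xi_0$, and suppose that each has a self-intersection at some height. If the distance from this height to the $x_n$ tends to infinity, \eqref{eq:neck} shows that each component of the level set is a convex curve with turning number one. When there are two components, $X_2>0$ on one of them by Lemma \ref{le:pos}, and $X_2<0$ on the other. So the level set is embedded.

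Otherwise the height stays within a bounded distance of some $x_n$, and by symmetry we can take $n$ odd. There $|g|\to\infty$, by \eqref{eq:flux}. Hence a multiple of
\[
X_1+iX_2=\tfrac12\Big(\int g\,dh-\overline{\int dh/g}\Big)
\]
converges, up to a constant, to a primitive of $dz/(z-s)^2$ if $n=1$, and to a primitive of $dh/\sinh^2((h-e_n)/2)$ otherwise. These are M\"obius functions of $z$ and of $e^h$ respectively. The convergence is $C^1$ for maps into the sphere, so $X_1+iX_2$ is eventually injective near this height. In both cases we have a contradiction.
\end{proof}

\section{The degree count and the proof of the main result}

Fix $0<t_1\le t_2$. We work in the space of pairs formed by a number $t$ and a configuration of type $\{0\}$, where either $t\in[t_1,t_2]$, or the configuration is symmetric and $t\in[0,t_2]$. Let $\mathcal K$ consist of $\xi_0$ and of all the embedded solutions in this space. By Propositions \ref{pr:comp} and \ref{pr:zero}, $\mathcal K$ is compact for the supremum norm, and $\delta_n\to0$ uniformly on $\mathcal K$.

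There is an $r>0$ such that the equations \eqref{eq:per} are defined in the $r$-neighbourhood of $\mathcal K$, and every solution in this neighbourhood belongs to $\mathcal K$. Indeed, suppose that nonembedded solutions converge to a point of $\mathcal K$. If this point is $\xi_0$, we contradict Proposition \ref{pr:zero}. Otherwise we translate a self-intersection to height $0$. The limit is then an element of $\mathcal K$ or a Riemann surface $2\pi R_t$, and we contradict Lemma \ref{le:open}.

Let $\e\in(0,r/2)$ be small. Choose $m$ with $e^{-cm}\le\e^2$, and then $N$ so large that, on $\mathcal K$, the gaps of index $|n|\geq N-m$ are well away from the tips and satisfy $|\delta_n|\le\e^2/2$. We split the parameters into
\[
\xi=\big(\bar a,\gamma,s^+,s^-,(\delta_n)_{0<|n|\le N}\big)
\]
and the \emph{tail} $(\delta_n)_{|n|>N}$. Let $\mathcal U$ be the open $\e^2/2$-neighbourhood of the projection of $\mathcal K$ to the variables $(t,\xi)$. It is invariant under $\rho$. If $(t,\xi)\in\overline{\mathcal U}$ and the tail is bounded by $\e$, then we are in the $r$-neighbourhood of $\mathcal K$, and Lemma \ref{le:tail} gives
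\begin{equation}\label{eq:tail}
\Phi_n=\sum_{|j|>N}L_{nj}\delta_j+O(\e^2)\qquad(|n|>N).
\end{equation}
The constant does not depend on $\e$. We fix $\e$ so small that, by Lemma \ref{le:L}, any system $L'\delta=O(\e^2)$ with this constant, where $L'$ satisfies \eqref{eq:L}, forces $\|\delta\|_\infty<\e$. We also require that $\delta=0$ be the only solution of empty type with $\|\delta\|_\infty\le\e$.

For $M>N$, set $\delta_n=0$ for $|n|>M$ and consider
\[
f_M=\big(\Theta,(\Phi_n)_{|n|\le M}\big)\qquad\text{on}\qquad
\mathcal W_M=\mathcal U\times(-\e,\e)^{2(M-N)}.
\]
For fixed $t$ this is a continuous map between spaces of dimension $2M+4$. It is equivariant under $\rho$, which has a $(-1)$-eigenspace of dimension $M+1$ in both the source and the target.

\begin{proposition}\label{pr:deg}
For all large $M$, the map $f_M$ has no zero on $\partial\mathcal W_M$, and for each $t\in[t_1,t_2]$ its degree at $0$ is odd.
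\end{proposition}

\begin{proof}
By \eqref{eq:tail}, a zero in $\overline{\mathcal W}_M$ has $|\delta_n|<\e$ for all $|n|>N$. Suppose that there are zeros with $(t,\xi)\in\partial\mathcal U$ for arbitrarily large $M$. By Lemmas \ref{le:g} and \ref{le:asy}, a subsequence converges componentwise to a solution of the full system with $(t,\xi)\in\partial\mathcal U$ and with tail bounded by $\e$. This solution belongs to $\mathcal K$, so $(t,\xi)\in\mathcal U$, a contradiction.

The restriction of $f_M$ to the symmetric configurations, viewed as a map into the fixed space of $\rho$, thus has a degree modulo $2$ which does not depend on $t\in[0,t_2]$. At $t=0$ its only zero is $\xi_0$, which is nondegenerate. So this degree is odd.

For $t\in[t_1,t_2]$, the degree of $f_M$ has the same parity as that of its restriction. To see this, approximate $f_M$ by a smooth equivariant map whose restriction has only nondegenerate zeros. Adding a small multiple of the odd variables to the odd components makes these zeros nondegenerate for the whole map. The other zeros then form a compact set on which $\rho$ acts freely, and their contribution is even.
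\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $M$ be large and assume first that $I$ is finite. The blocks $[\nu-M,\nu+M]$, $\nu\in I$, are disjoint. Let $J$ be a finite interval of integers which contains them. We consider the configurations of type $I$ with the following parameters:
\begin{itemize}
\item $t\in[t_1,t_2]$;
\item for each $\nu\in I$, a vector $\xi_\nu$ with $(t,\xi_\nu)\in\mathcal U$, which describes the handle and the gaps of index $0<|n-\nu|\le N$;
\item $\delta_n\in(-\e,\e)$ for the other indices $n\in J$, and $\delta_n=0$ for $n\notin J$.
\end{itemize}
On this domain let $f=\big((\Theta_\nu)_{\nu\in I},(\Phi_n)_{n\in J}\big)$. By Lemma \ref{le:g}, it is well defined on the closure when $M$ is large. Let $\tilde f$ be the product of one copy of $f_M$ for each block and of the restriction of $L$ to the indices of $J$ outside the blocks. By Proposition \ref{pr:deg}, $\tilde f$ has odd degree for each $t$.

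We claim that, if $M$ is large independently of $I$ and $J$, the map $\tau f+(1-\tau)\tilde f$ has no zero on the boundary for any $\tau\in[0,1]$. By Lemma \ref{le:tail}, its components with index at distance more than $N$ from $I$ have the form $L'\delta+O(\e^2)$. Here $L'$ is a convex combination of a restriction of $L$ and of its block diagonal part, so it satisfies \eqref{eq:L}. Hence $|\delta_n|<\e$ for these indices at any zero. Next, suppose that there are zeros with $(t,\xi_\nu)\in\partial\mathcal U$ for arbitrarily large $M$. We shift the indices so that $\nu=0$ and pass to a componentwise limit. The other handles escape to infinity. By Lemma \ref{le:g}, each component of $f$ and of $\tilde f$ converges to the corresponding component of the system of type $\{0\}$. The limit is a solution with $(t,\xi)\in\partial\mathcal U$, which we have seen to be impossible. This proves the claim.

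So $f$ has odd degree for every $t\in[t_1,t_2]$. By the continuation property of the degree, it has a compact connected set of zeros which projects onto $[t_1,t_2]$. We now let $J$ exhaust $\Z$ and, if $I$ is infinite, we exhaust $I$ by finite subsets at the same time. The parameters lie in a compact metrizable product space, so a subsequence of these connected sets converges in the Hausdorff sense. The limit is compact and connected, and it projects onto $[t_1,t_2]$. By Lemma \ref{le:g}, it consists of solutions of \eqref{eq:per} of type $I$.

It remains to show that these solutions are embedded when $M$ is large, independently of $I$. If not, take a sequence of nonembedded ones with $M\to\infty$, and translate a self-intersection to height $0$. If some handle stays at a bounded distance, the limit is a solution of type $\{0\}$ in the $r$-neighbourhood of $\mathcal K$, so it is embedded. If no handle does, the limit is a solution of empty type with $\|\delta\|_\infty\le\e$, so it is $2\pi R_t$. Both cases contradict Lemma \ref{le:open}.

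By Lemma \ref{le:X}, the surfaces $X/2\pi$ have the required properties.
\end{proof}

Theorem \ref{th:1} follows by taking $t_1=t_2=t$ and $|I|=k$.

\section{Appendix A}

We prove Lemma \ref{le:g}. Let $u$ be harmonic above some height, with Neumann boundary condition, zero flux through the levels and finite energy. Let $E(x)$ be its energy above height $x$. Outside the overlaps a level is connected and has length $\pi$. If $\bar u$ is the mean of $u$ on it, Green's formula and Poincar\'e's inequality give
\begin{equation}\label{eq:sv}
E(x)=-\int(u-\bar u)\,\partial_xu\,dy\le-\tfrac12E'(x).
\end{equation}
Hence $E$ decays exponentially, at a uniform rate. The same holds downwards.

Let $(P,P')$ be one of the pairs $(e_n,e_{n+1})$ or $(Q_\nu^-,Q_\nu^+)$. Choose a function $G^0$ which satisfies the Neumann condition and behaves like $\log|w|$ at $P$ and like $-\log|w|$ at $P'$, where $w$ is a local conformal coordinate. Outside one or two pieces of $A$ of bounded size and geometry containing $P$ and $P'$, we take $G^0$ to be constant, except between the pieces, where it is $x$ plus a constant. (The function $x$ satisfies the Neumann condition, and its flux is $\pi$.) We can arrange that $\Delta G^0$ is bounded, and it has mean zero on each piece. By Poincar\'e's inequality, we can add to $G^0$ a function of uniformly bounded energy so as to obtain a harmonic function $G_{P,P'}$ with Neumann boundary condition.

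The gradient of $G_{P,P'}$ is uniformly bounded away from $P$ and $P'$. By \eqref{eq:sv}, it decays exponentially away from the interval between their heights. Its flux through $\kappa_n$ is $\pi$ if this curve separates $P$ from $P'$, and $0$ otherwise. We can therefore define $\log|g|$, up to a constant, by
\[
d\log|g|=\sum_n(-1)^n\,dG_{e_n,e_{n+1}}+\sum_\nu dG_{Q_\nu^-,Q_\nu^+}.
\]
The conjugate function has period $2\pi$ along the $\kappa_\nu$, which generate the homology of $A$. So $g$ is single valued. It satisfies (i)--(iv), with the uniform bound.

If $g_1$ and $g_2$ satisfy (i)--(iv), then $\log|g_1/g_2|$ is harmonic, with Neumann boundary condition, zero flux and bounded gradient. The argument of \eqref{eq:sv} shows that its energy in $|x|\le R$ either vanishes or grows exponentially with $R$. So it vanishes, which proves uniqueness. This argument also applies in the limit domains, where some ends or tips have disappeared. The continuity statement follows from the uniform bound, normal families and uniqueness.

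\section{Appendix B}

We complete the proof of Lemma \ref{le:a}. The form $\Omega$ is nonnegative along the boundary of the annulus $A_\infty\cup\{P^\pm\}$, has no residues, and has one of the divisors \eqref{eq:div}. We must show that $\Re\int_{\kappa_0}\Omega\ne0$.

We use Jacobi's elliptic functions. In this appendix $k$ is their modulus, $k'=\sqrt{1-k^2}$, and $K,K',E$ are the complete integrals. We identify the annulus with $\{0\le\Im w\le K'\}/2K\Z$, so that $S^+$ corresponds to the real axis and the pole of $\Omega$ on this axis is $w=0$.

Write $\Omega=\phi^2\,dw$. Along $\kappa_0$, the argument of $g$ varies by $2\pi$. The argument of $dh/dw$ has no net variation: this is clear when $a>0$, and it holds in general by continuity. So $\phi(w+2K)=-\phi(w)$. Since $\phi$ is real on one boundary line and imaginary on the other, we also have $\phi(w+2iK')=-\phi(w)$. Hence $\phi$ is a linear combination of $\ds w$ and, in the second case of \eqref{eq:div}, of $\ds(w-P^-)$. The function $\ds$ is odd and $\Omega$ has no residue at $0$, so in the second case $\ds P^-=0$, that is, $P^-=K+iK'$. Thus, up to a real factor,
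\[
\phi=\ds w+\mu\sd w,\qquad\mu\in\R,
\]
with $\mu=0$ in the first case. Let $D=E-k'^2K>0$. We have $\ds^2(u+iK')=-k^2\cn^2u$, $\int_0^Kk^2\cn^2=D$ and $\int_0^Kk^2k'^2\sd^2=D$. So the period of $\Omega$ is a nonzero real multiple of
\[
\psi(\mu)=-D+2K\mu+\frac{D}{k^2k'^2}\,\mu^2 .
\]
Since $\psi(0)\ne0$, the first case is settled.

In the second case the zeros of $\phi$ are the solutions of $\ds^2w=-\mu$. So for some $u\in(-K,K)$,
\[
e_0=u+iK',\qquad Q^-=-u+iK',\qquad\mu=k^2\cn^2u.
\]
As $\rho$ exchanges $e_1=0$ and $e_0$, it is the map $w\mapsto u+iK'-w$, and $P^+=\rho(P^-)=u-K$. The height function is harmonic, with Neumann boundary condition and logarithmic poles at $P^\pm$. In terms of Jacobi's theta functions, its value at the point $v+iK'$, $|v|<K$, is therefore
\[
\log H_1(v)-\log\Theta_1(v-u)+\text{const}.
\]
This has a critical point at $Q^-$, that is, at $v=-u$. Since $H_1$ and $\Theta_1$ are even, we get
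\[
(\log H_1)'(u)=(\log\Theta_1)'(2u).
\]
Now $H_1$ and $\Theta_1$ are strictly decreasing on $(0,K)$, while $\Theta_1$ is increasing on $(K,2K)$. Hence $|u|<K/2$, and
\[
\mu>k^2\cn^2(K/2)=k'(1-k').
\]
The function $\psi$ is increasing for $\mu>0$, and
\[
\psi\big(k'(1-k')\big)=\frac{2k'}{1+k'}\,(k^2K-D)=\frac{2k'}{1+k'}\,(K-E)>0 .
\]
So $\psi(\mu)>0$, as required.

\end{document}
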